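\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[noadjust]{cite}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sS}{\mathscr S}
\newcommand{\sM}{\mathscr M}
\newcommand{\sK}{\mathscr K}
\newcommand{\sW}{\mathscr W}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\makeatletter
\def\@secnumfont{\bfseries}
\makeatother

\begin{document}

\title[Hypergraph Catalan numbers and L\'evy matrices]{Hypergraph
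Catalan numbers and the critical behavior of L\'evy matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Matrix models, Catalan numbers, L\'evy matrices, Anderson transition}
\subjclass[2020]{Primary 60B20; Secondary 05A15, 82B44}

\begin{abstract}
The hypergraph Catalan numbers $C_n^{(m)}$ of Gunnells describe the
large $N$ limit of a formal matrix model.  Their functional equation
still makes sense for $0<m<1$, and there it governs an actual random
matrix, the L\'evy matrix of index $\alpha=2m$.  When $\alpha<1$ this
matrix passes from extended to localized eigenvectors at an energy
$E_*$.  We extend Gunnells's equation to an exact equation for the
whole law of the limiting resolvent, whose linear part is diagonal in
the Mehler--Fock transform.  With it we find the asymptotics at the
transition: for every $\alpha\in(0,1)$ the typical local density of
states is $(K+o(1))\exp(-c/\sqrt{E_*-E})$, where $c$ is explicit in
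terms of the generating function of the $C_n^{(m)}$.  This answers a
question of Tarquini, Biroli, and Tarzia.  We also prove a limit law
for the local density of states and find the asymptotics of its second
moment.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\subsection{}
The Catalan numbers $1,1,2,5,14,\dotsc$ count closed walks on trees
that use each edge twice, and for this reason they are the even
moments of the semicircle law.  Gunnells \cite{gencat} obtained the
\emph{hypergraph Catalan numbers} $C_n^{(m)}$ by asking that each edge
be used $2m$ times.  He showed that their generating function
$F_m(x)=\sum_n C_n^{(m)}x^n$ is determined by
\begin{equation}\label{eq:gunnells}
F_m=1+\frac{f_m^2}{x},\qquad f_m=x\,\ell_m(f_m),\qquad
\ell_m(x)=\sum_{d\geq0}\frac{\Gamma(md+m)}{\Gamma(m)\,d!}
\Bigl(\frac{x}{\Gamma(1+m)}\Bigr)^d .
\end{equation}
For instance $F_2=1+x+6x^2+57x^3+\dotsb$.  These numbers are the
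limiting moments of the hypergraph matrix model \cite{dg,gf}, and
Hainzl \cite{hainzl} has proved the asymptotics conjectured for them
in \cite{gencat}.

\subsection{}
For $m\geq2$ the hypergraph matrix model is not built from a
probability measure, so it has no spectrum to study.  However,
\eqref{eq:gunnells} defines numbers $C_n^{(m)}$ for all real $m>0$, and
for $m<1$ they belong to a true random matrix.

Put $\alpha=2m$.  A \emph{L\'evy matrix} is a real symmetric $N\times
N$ matrix $H_N=N^{-1/\alpha}(x_{ij})$, where the $x_{ij}$, $i\leq j$,
are independent copies of a symmetric random variable with
$\PP(|x_{ij}|>s)\sim s^{-\alpha}$.  For $z=E+i\eta$ with $\eta>0$, a
diagonal entry of $(H_N-z)^{-1}$ converges in law as $N\to\infty$ to a
random variable $R(z)$ \cite{bcc}.  Its mean is the Stieltjes transform
of the limiting eigenvalue distribution, which was determined in
\cite{cb,bag,bdg}.  We will see that the equations found there are
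\eqref{eq:gunnells} in other coordinates: for $|z|$ large,
\begin{equation}\label{eq:link}
-z\,\EE R(z)=\sum_{n\geq0}C_n^{(m)}x^n,\qquad
x=x(z)=-\frac{\pi m}{\sin\pi m}\,(-iz)^{-\alpha}.
\end{equation}

\subsection{}\label{ss:history}
From now on $0<\alpha<1$.  Then $H_N$ has an Anderson transition.  Its
order parameter is the \emph{local density of states} $\Im R(E+i\eta)$.
As $\eta\downarrow0$ this stays positive when $|E|$ is less than the
\emph{mobility edge} $E_*$, and tends to $0$ when $|E|>E_*$.  The
transition was predicted by Cizeau--Bouchaud \cite{cb}, and
Tarquini--Biroli--Tarzia \cite{tbt} found a closed equation for $E_*$.
Aggarwal--Bordenave--Lopatto \cite{abl} proved that there is
delocalization below the smallest positive root of this equation and
localization above the largest, and that the two roots agree for
$\alpha$ near $0$ or $1$.  In our coordinates the equation reads
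$|Z(E)|=1$, where
\begin{equation}\label{eq:Z}
Z(E)=\sin\pi m+\frac{\pi\,\Gamma(1+m)}{\Gamma(1-m)\Gamma(\frac12+m)^2}
\Bigl(\frac{f_m(x)}{xf_m'(x)}-1\Bigr),\qquad x=x(E),
\end{equation}
and $f_m$ is continued analytically along the ray $\{x(E)\mid E>0\}$.

These results do not say how the order parameter vanishes.  In
\cite{tbt} the reciprocal of its typical value $\exp(\EE\log\Im R)$ is
interpreted, up to a smooth factor, as the size that $H_N$ must exceed
before it looks delocalized.  The authors ask for the form of the
divergence of this size, and expect $e^{c/(E_*-E)^a}$ for some $a$ and
$c$.

\subsection{}
Our main result determines the divergence up to a factor $1+o(1)$.  We
will check that $|Z|^2-1$ has one positive zero $E_*$, and that this
zero is simple.  Write $\psi_1=(\log\Gamma)''$ and put
\begin{equation}\label{eq:c}
c_\alpha=\pi\left(\frac{\pi^2-2\psi_1(\frac12+m)\bigl(1-\sin(\pi m)\Re Z(E_*)\bigr)}
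{-(|Z|^2)'(E_*)}\right)^{1/2},\qquad
V(E)=\exp\frac{c_\alpha}{\sqrt{E_*-E}} .
\end{equation}

\begin{thm}\label{thm:main}
Let $0<\alpha<1$.  Then $0<c_\alpha<\infty$, and there are constants
$K_\alpha,K_\alpha'\in(0,\infty)$ with the following properties.  Let
$z=E+i\eta$, where $E\uparrow E_*$ and $\eta$ varies in any way subject
to $0<\eta\leq e^{-1/(E_*-E)}$.  Then
\begin{enumerate}
\item[(i)] $V(E)\Im R(z)$ converges in law to a random variable with
values in $(0,\infty)$, whose law depends only on $\alpha$;
\item[(ii)] $\exp\bigl(\EE\log\Im R(z)\bigr)\sim K_\alpha/V(E)$;
\item[(iii)] $\EE\bigl(\Im R(z)\bigr)^2\sim K_\alpha'\,V(E)$.
\end{enumerate}
\end{thm}

Thus $a=1/2$, the constant $c$ is explicit, and there is no power of
$E_*-E$ in front of the exponential.  The second moment in (iii) is the
resolvent form of the inverse participation ratio of the eigenvectors.

\subsection{}
An essential singularity with exponent $1/2$ was predicted for sigma
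models and the Anderson model on regular trees by Efetov
\cite{efetov}, Zirnbauer \cite{zirnbauer}, and Mirlin--Fyodorov
\cite{mf}.  The picture behind our proof is theirs: half a period of a
sine wave must fit between two boundary layers.  So is the idea of
using harmonic analysis on the hyperbolic plane.  The same picture
describes fronts with a cutoff \cite{bd} and killed branching Brownian
motion \cite{bbs}.  The closest rigorous work is that of
Poudevigne--Wildemann \cite{pw}, who prove upper and lower bounds of
this shape, with unspecified constants in the exponent, for the
$\mathbb H^{2|2}$ model on a tree.

The main new tool is Theorem \ref{thm:exact}.  Bordenave--Guionnet
\cite{bg} encoded the law of $R(z)$ in a function of one variable, and
gave a fixed point equation for it involving a nonlinear multiple
integral.  We show that this function satisfies an equation in which
the nonlinearity is Gunnells's $\ell_m$, applied pointwise, and
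everything else is a Mehler--Fock multiplier.  At a zero of the symbol
of the linearized equation the linear terms cancel exactly, and what
remains is a quantization condition for the order parameter.

In \S\ref{s:levy} we prove \eqref{eq:link}, and in \S\ref{s:exact} the
exact equation.  In \S\ref{s:edge} we study the zero $E_*$.  In
\S\ref{s:linear} we obtain rough bounds for the order parameter on the
two sides of $E_*$, and in \S\ref{s:asymp} we prove Theorem
\ref{thm:main}.

\section{Connection with L\'evy matrices}\label{s:levy}

\subsection{}
Throughout $m=\alpha/2<1/2$ and $t=\sin\pi m$.  Powers are principal,
and implied constants may depend on $\alpha$.  Consider the tree with
root $o$ in which each vertex has infinitely many children, joined to
it by edges of weights $\sqrt{\xi_j}$.  Here the $\xi_j$ form a Poisson
process of intensity $m\xi^{-m-1}d\xi$, chosen independently at each
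vertex.  Let $T$ be the weighted adjacency operator.  We use the
following results of Bordenave--Caputo--Chafa\"{\i} \cite[\S\S2, 4 and
Appendix A]{bcc}.  Almost surely $T$ is essentially self-adjoint on the
finitely supported vectors.  The limit $R=R(z)$ is the diagonal entry
of $(T-z)^{-1}$ at $o$.  Finally
\begin{equation}\label{eq:rde}
R=-1/Y,\qquad Y=z+\sum_j\xi_jR_j,
\end{equation}
where the $R_j$ are independent copies of $R$, independent of the
$\xi_j$.  We write
\[
Y=X+iJ,\qquad I=\Im R,\qquad h=-iY,\qquad r=-iR=1/h,
\]
so that $\Re h=J$ and $\Re r=I$.  We measure the order parameter by
\[
\delta=\delta(z)=(\EE I^m)^{1/m},
\]
which is continuous in the upper half plane.

\subsection{}
If the $w_j$ are independent copies of a variable $w$ with $\Re w\geq0$
and $\EE|w|^m<\infty$, then Campbell's formula gives
\begin{equation}\label{eq:campbell}
\EE\exp\Bigl(-\sum\xi_jw_j\Bigr)=\exp(-\gamma\,\EE w^m),\qquad\gamma:=\Gamma(1-m).
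\end{equation}
Let $S$ be the positive stable variable with $\EE e^{-kS}=e^{-k^m}$.
By \eqref{eq:campbell}, $J$ has the law of
$\eta+\gamma^{1/m}\delta S$.  For $u\geq0$ put
\[
y_z(u)=\EE(r+2uI)^m,\qquad G_z(u)=\EE(h+2uJ)^{-m},\qquad y(z)=y_z(0)=G_z(0).
\]
Up to a change of variable $y_z$ is the function of \cite{bg}.  For
$k\geq0$ we have
\begin{equation}\label{eq:laplace}
\EE e^{-k(h+2uJ)}=\exp\bigl(ik(z+2iu\eta)-\gamma k^my_z(u)\bigr),
\end{equation}
so $y_z$ determines the law of $R$.  Integrating in $k$ gives
\begin{equation}\label{eq:G}
G_z(u)=\Phi_{z+2iu\eta}\bigl(y_z(u)\bigr),\qquad
\Phi_z(y):=\frac1{\Gamma(m)}\int_0^\infty k^{m-1}e^{ikz-\gamma k^my}\,dk .
\end{equation}
For any $c>0$, the function $\Phi$ and each of its derivatives is
bounded on $\{\Im z\geq0,\ \Re y\geq c\}$.  Scaling and analytic
continuation show that for $z\neq0$
\begin{equation}\label{eq:Phig}
\Phi_z(y)=(-iz)^{-m}g\bigl(\gamma(-iz)^{-m}y\bigr),
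\end{equation}
where $g$ is the entire function
\[
g(v)=\frac1{\Gamma(m)}\int_0^\infty k^{m-1}e^{-k-vk^m}dk=\ell_m\bigl(-\Gamma(1+m)v\bigr).
\]

\begin{lem}\label{lem:y}
Let $\sS=\{y\neq0 : |\arg y|<\pi m/2\}$.
\begin{enumerate}
\item[(i)] $\EE|R|^m$ is bounded in the upper half plane.  On bounded
subsets we have $\EE|R|^m\gtrsim1$ and $\eta\lesssim\delta$, and $|Y|$
is stochastically dominated by a constant multiple of $1+S$.
\item[(ii)] The function $y(z)$ extends to a locally Lipschitz map from
the closed upper half plane to $\sS$.  It is analytic at each $E>0$.
\item[(iii)] $\EE R$ extends continuously to $\RR$, with positive
imaginary part.
\end{enumerate}
\end{lem}

\begin{proof}
We have $y=\Phi_z(y)$, hence $|y|\lesssim1/\Re y$.  Also $\Re
y\geq\cos(\pi m/2)\EE|R|^m$.  So $\EE|R|^m$ is bounded.  Then
$|Y|\leq|z|+\sum\xi_j|R_j|$ and $I\geq\eta/|Y|^2$ give the rest of (i).

By (i), any limit point $y_0$ of $y(z)$ as $z\to E\in\RR$ is a nonzero
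fixed point of $\Phi_E$ in $\overline{\sS}$.  For nonzero
$y\in\overline{\sS}$ we have
\[
\Phi_E(y)=\EE\bigl(-iE+(\gamma y)^{1/m}S\bigr)^{-m}.
\]
(For $\eta>0$ this is Fubini's theorem, and we may let
$\eta\downarrow0$ because $S$ has a bounded density.)  The variable on
the right lies in $\overline{\sS}$.  If $y$ lies on one boundary ray of
$\sS$, then for large $S$ this variable lies on the other, so $y$ is
not fixed.  Thus $y_0\in\sS$.  Moreover $\Phi_E$ maps $\sS$ into itself
and is not the identity.  By the Schwarz lemma $y_0$ is its only fixed
point, and $\Phi_E'(y_0)\neq1$.  Hence $y(z)$ and
$y'(z)=\partial_z\Phi/(1-\partial_y\Phi)$ extend continuously to $\RR$.
Analyticity follows from \eqref{eq:Phig} and the implicit function
theorem.  Finally (iii) follows from
\begin{equation}\label{eq:mean}
\EE r=\int_0^\infty e^{ikz-\gamma k^my(z)}dk=\EE\bigl(-iz+(\gamma y(z))^{1/m}S\bigr)^{-1}.
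\end{equation}
\end{proof}

\subsection{}
Put $v=\gamma(-iz)^{-m}y(z)$.  By \eqref{eq:Phig} the fixed point
equation becomes
\begin{equation}\label{eq:v}
v=\gamma(-iz)^{-\alpha}g(v).
\end{equation}
This says that $f=-\Gamma(1+m)v$ satisfies $f=x\ell_m(f)$ with
$x=x(z)$.  Since $f\to0$ as $z\to\infty$, it is the series $f_m(x)$ for
large $|z|$, and its continuation elsewhere.  Integration by parts
gives
\begin{equation}\label{eq:parts}
\int_0^\infty e^{-k-vk^m}dk=1-\Gamma(1+m)\,vg(v).
\end{equation}
So \eqref{eq:mean} becomes $-z\EE R=1+f^2/x$, which proves
\eqref{eq:link}.  For $E>0$ we put
\begin{equation}\label{eq:phi}
\varphi(E)=-\Phi_E'(y(E))=-\frac{vg'(v)}{g(v)}=\frac{f_m(x)}{xf_m'(x)}-1 .
\end{equation}

\section{A functional equation for the order parameter}\label{s:exact}

\subsection{}
Gunnells's equation is the statement $y_z(0)=G_z(0)$.  We now relate
$y_z$ and $G_z$ on the whole half line.  Let $m<\Re\tau<1-m$, and let
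$P_\tau(u)={}_2F_1(\tau,1-\tau;1;-u)$.  This is the Legendre function
of degree $-\tau$ at $1+2u$, and it is $O(u^{-\tau'})$ at infinity for
some $\tau'>m$.  Define
\[
\sM_\tau[F]=\int_0^\infty P_\tau(u)F'(u)\,du,\qquad
Q_\tau=\frac{\pi\,\Gamma(1+m)}{\Gamma(1-m)\Gamma(\tau+m)\Gamma(1-\tau+m)} .
\]

\begin{thm}\label{thm:exact}
For all $z$ in the upper half plane and $m<\Re\tau<1-m$, we have
\begin{equation}\label{eq:exact}
\sin(\pi m)\,\sM_\tau[y_z]-\sin(\pi\tau)\,\sM_\tau[\,\overline{y_z}\,]
=Q_\tau\,\sM_\tau\bigl[u\mapsto\Phi_{z+2iu\eta}(y_z(u))\bigr].
\end{equation}
\end{thm}

For example, if $z$ is purely imaginary then $r$ is positive, and
$y_z(u)$ and $G_z(u)$ equal $(1+2u)^{\pm m}y(z)$.  In this case
\eqref{eq:exact} is a relation between two values of the Mellin
transform of the Legendre function.

\begin{proof}
For $\Re w>0$ and $s=\pm m$, let $B_s(w)$ be the transform $\sM_\tau$
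of $u\mapsto(w+2u\Re w)^s$.  We show that for every complex number $h$
with $\Re h>0$,
\begin{equation}\label{eq:pointwise}
\sin(\pi m)B_m(1/h)-\sin(\pi\tau)B_m(1/\bar h)=Q_\tau B_{-m}(h).
\end{equation}
The integral of the absolute value of the integrand in $B_s(w)$ is
$O((\Re w)^s)$.  So we may take expectations in \eqref{eq:pointwise},
and by \eqref{eq:G} this gives the theorem.

Write $F_{[s]}(\zeta)={}_2F_1(\tau,1-\tau;1-s;\zeta)$.  By
\cite[7.512.10]{gr} and Euler's transformation \cite[9.131.1]{gr}, for
$\Re\zeta<1$ we have
\[
\int_0^\infty P_\tau(u)(u+1-\zeta)^{s-1}du=C_s(1-\zeta)^sF_{[s]}(\zeta),\qquad
C_s=\frac{\Gamma(\tau-s)\Gamma(1-\tau-s)}{\Gamma(1-s)^2}.
\]
Take $\zeta=\bar h/(h+\bar h)$.  Then
$B_s(h)=sC_sh^sF_{[s]}(\zeta)$.  Replacing $h$ by $1/h$ changes $\zeta$
to $1-\zeta$, and replacing $h$ by $1/\bar h$ fixes $\zeta$.  Gauss's
connection formula \cite[9.131.2]{gr}, followed by Euler's
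transformation, gives
\[
F_{[m]}(1-\zeta)-\frac{\sin\pi\tau}{\sin\pi m}\Bigl(\frac{1-\zeta}{\zeta}\Bigr)^mF_{[m]}(\zeta)
=\frac{\Gamma(1-m)\Gamma(-m)}{\Gamma(\tau-m)\Gamma(1-\tau-m)}F_{[-m]}(\zeta).
\]
Multiply by $m\sin(\pi m)C_mh^{-m}$.  Since $(1-\zeta)/\zeta=h/\bar h$,
the left side becomes that of \eqref{eq:pointwise}.  The right side
becomes $-\sin(\pi m)h^{-m}F_{[-m]}(\zeta)$, and this is $Q_\tau
B_{-m}(h)$ because $mQ_\tau C_{-m}=\sin\pi m$.
\end{proof}

\subsection{}
We separate the linear part of \eqref{eq:exact}.  Let $E$ lie in a
compact subset of $(0,\infty)$, let $\eta\leq1$, and put
\[
d(u)=y_z(u)-y(z),\qquad N(u)=G_z(u)-y(z)+\varphi(E)d(u),\qquad
Z_\tau=Q_\tau\varphi(E)+t .
\]
Thus $Z_{1/2}$ is the function $Z$ of \eqref{eq:Z}.  Suppose that
$\tau$ is real or that $\Re\tau=1/2$.  Then $P_\tau$, $Q_\tau$, and
$\sin\pi\tau$ are real, and with $D=\sM_\tau[d]$ the theorem reads
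\begin{equation}\label{eq:DN}
Z_\tau D-\sin(\pi\tau)\bar D=Q_\tau\sM_\tau[N].
\end{equation}
If $\chi=\arg Z_\tau$, this is equivalent to the two equations
\begin{equation}\label{eq:split}
\begin{aligned}
(|Z_\tau|-\sin\pi\tau)\Re(e^{i\chi/2}D)&=Q_\tau\Re(e^{-i\chi/2}\sM_\tau[N]),\\
(|Z_\tau|+\sin\pi\tau)\Im(e^{i\chi/2}D)&=Q_\tau\Im(e^{-i\chi/2}\sM_\tau[N]).
\end{aligned}
\end{equation}

We will need bounds for $d$ and $N$.  For $\Re w\geq0$ and $a\geq0$,
the difference $(w+a)^m-w^m=m\int_0^a(w+s)^{m-1}ds$ has nonnegative
real part and modulus at most $\min(a^m,a|w|^{m-1})$.  Put
\[
\rho=I/|R|,\qquad M(\tau)=\EE\bigl[|R|^m(\rho/\delta)^\tau\bigr],
\]
so that $M(m)=1$.  Then
\begin{equation}\label{eq:dbound}
\Re d(u)\geq0,\qquad |d(u)|\leq M(\tau)(2u\delta)^\tau\quad(m\leq\tau\leq1).
\end{equation}
Write $N=N_1+N_2$, where $N_1=\Phi_z(y+d)-\Phi_z(y)-\Phi_z'(y)d$ and
$y=y(z)$.  By \eqref{eq:G} and Lemma \ref{lem:y} we have
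$|N_2|\lesssim\min(1,u\eta)+\eta|d|$.  Therefore, for each
$\tau\in(m,1/2)$,
\begin{equation}\label{eq:Nbound}
|N_1|\lesssim\min(|d|,|d|^2),\qquad
\int_0^\infty(1+u)^{-1-\tau}|N_2|\,du\lesssim\eta^\tau .
\end{equation}
Both $d$ and $N$ vanish at $0$ and are $O(u^m)$ at infinity, so for
them $\sM_\tau[F]=-\int P_\tau'F\,du$.

\section{The mobility edge}\label{s:edge}

\subsection{}
The exponent $1/2$ in Theorem \ref{thm:main} depends on the fact that
$|Z|$ crosses $1$ with nonzero slope.

\begin{prop}\label{prop:edge}
We have $\Re\varphi>0$.  There is $E_*>0$ such that $|Z|>1$ on
$(0,E_*)$, $|Z|<1$ on $(E_*,\infty)$, and $(|Z|^2)'(E_*)<0$.
\end{prop}

We show first that $|Z|\leq1$ forces $\Im v$ to be small, and then that
$|Z|$ decreases wherever this holds.

\subsection{}\label{ss:constants}
We need some numerical facts.  Regard $Q=Q_{1/2}$ as a function of
$m\in[0,\frac12]$.  Then $-(\log
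Q)''=\psi_1(1-m)-\psi_1(1+m)+2\psi_1(\frac12+m)$ is positive and
convex, with values $\pi^2$ and $4+\pi^2/3$ at the endpoints.  So $\log
Q$ is concave, and
\begin{equation}\label{eq:Q}
\log Q\geq m(4\log2-\pi^2m/2).
\end{equation}
As $Q=1$ at $m=0$ and $Q=\pi/2$ at $m=\frac12$, it follows that $Q>1$
for $m>0$, and that $Q>\sqrt2$ for $m\geq\frac14$.

Let $p=1/m$, and let $U,U'$ be independent with density
$e^{-u^p}/\Gamma(1+m)$ on $(0,\infty)$.  Then $g(v)=\EE e^{-vU}$.  Put
$g_j(v)=\EE U^je^{-vU}$ and $\mu_j=\EE U^j=\Gamma(jm+m)/\Gamma(m)$.  Let
$n$ be the law of $U+U'$, weighted by the nonnegative factor $\frac
p2(U^p-U'^p)(U-U')$.  Since $p\,\EE U^{p+j}=(j+1)\mu_j$, the first
moments of $n$ are
\[
n_0=\mu_1,\qquad n_1=2\mu_2,\qquad n_2=3\mu_3+\mu_1\mu_2,\qquad n_3=4\mu_4+4\mu_1\mu_3 .
\]
The ratios
$\mu_{j+1}\mu_{j-1}/\mu_j^2=\prod_{i\geq0}\bigl(1-m^2/(i+jm+m)^2\bigr)^{-1}$
increase with $m$.  Hence so do the ratios $\mu_{j+1}/(\mu_j\mu_1)$,
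and so do the three quantities below.  Evaluating at $m=\frac12$ gives
\begin{equation}\label{eq:moments}
\frac{n_2}{n_0\mu_1^2}\leq\frac{7\pi}2<11,\qquad
\frac{n_3}{n_1\mu_1^2}\leq3\pi+4<14,\qquad
\frac{\mu_5}{\mu_3\mu_1^2}\leq2\pi .
\end{equation}
For $m\leq\frac14$ the first is at most
$3\Gamma(\frac14)^2\pi^{-3/2}+\sqrt2<8.5$.

By \eqref{eq:phi} we have $\varphi(E)=\tilde\varphi(v)$, where
$\tilde\varphi=vg_1/g$.  Integration by parts gives $g=vg_1+pg_p$, so
\begin{equation}\label{eq:phiprime}
1-\tilde\varphi=\frac{pg_p}{g},\qquad
\tilde\varphi'(v)=\frac1{g(v)^2}\int e^{-vs}\,n(ds).
\end{equation}
For $E>0$ write $v=a+ib=|v|e^{i\theta}$.  By Lemma \ref{lem:y} we have
$0<\theta<\pi m$, and by \eqref{eq:v} we have $\arg g(v)=-\beta$, where
$\beta=\pi m-\theta$.  Finally, for $|\arg v|<\pi m$,
\begin{equation}\label{eq:gS}
g(v)=\EE(1+v^pS)^{-m},\qquad g_1(v)=\mu_1\EE(1+v^pS)^{-2m};
\end{equation}
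this is Fubini's theorem for $v>0$, and continues analytically.  Thus
\begin{equation}\label{eq:phiS}
\varphi=\mu_1|v/g(v)|\;\EE\bigl[e^{i\pi m}(1+v^pS)^{-2m}\bigr].
\end{equation}
The variable in brackets has argument in $(-\pi m,\pi m)$, and so does
$\varphi$.

\begin{lem}\label{lem:small}
If $|Z(E)|\leq1$, then
\[
\pi m+\beta\leq\frac\pi2,\qquad b^2n_2<\frac{\pi^2}4n_0,\qquad
b^2n_3<6n_1,\qquad b^2\mu_5<10\mu_3 .
\]
\end{lem}

\begin{proof}
Put $\Lambda=(1+t)Q$.  The hypothesis gives
$\Re\varphi\leq(1-t)/Q=\cos^2(\pi m)/\Lambda$.  Let
$\Upsilon=|1+v^pS|^{-m}\geq(1+|v|^pS)^{-m}$.  By \eqref{eq:phiS},
\[
\Re\varphi\geq\cos(\pi m)\,\mu_1|v|\,\EE\Upsilon^2/|g(v)|.
\]
We bound the right side in two ways.  By \eqref{eq:parts} the function
$ug(u)$ increases for $u>0$, so $|g(v)|\leq g(a)\leq g(|v|)/\cos\pi m$;
and $\mu_1\EE\Upsilon^2\geq g_1(|v|)$.  Alternatively
$\EE\Upsilon^2/|g(v)|\geq\EE\Upsilon\geq g(|v|)$.  Therefore
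\begin{equation}\label{eq:two}
\tilde\varphi(|v|)\leq1/\Lambda,\qquad \mu_1|v|\,g(|v|)\leq\cos(\pi m)/\Lambda .
\end{equation}

Suppose $m\leq\frac14$.  Then $\pi m+\beta<2\pi m\leq\pi/2$.  On the
positive axis $g_p/g_1$ decreases, so
$\tilde\varphi(u)/(1-\tilde\varphi(u))=ug_1/(pg_p)\geq\mu_1u$.  The
first bound in \eqref{eq:two} now gives $\mu_1b\leq t/(\Lambda-1)$.  By
\eqref{eq:Q} and $t\leq\pi m$,
\[
\frac{\Lambda-1}{t}=1+(Q-1)\Bigl(1+\frac1t\Bigr)
\geq1+\Bigl(4\log2-\frac{\pi^2m}2\Bigr)\Bigl(m+\frac1\pi\Bigr)>1.87,
\]
where the last step is checked at $m=0$ and $m=\frac14$ and follows in
between by concavity.  Since $8.5/1.87^2<\pi^2/4$ and $1.87^{-2}<0.3$,
the claims follow from \S\ref{ss:constants}.

Suppose $m\geq\frac14$.  Then $\Lambda>1+\sqrt2$.  Let
$x_0=\frac34\cos\pi m<0.54$.  By Jensen's inequality $g(u)\geq
e^{-\mu_1u}$.  If $\mu_1|v|\geq x_0$, then $\mu_1|v|g(|v|)\geq
x_0e^{-x_0}>0.43\cos\pi m$, contrary to \eqref{eq:two}.  So
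$\mu_1|v|<x_0$ and $\mu_1b<3/8$, and \eqref{eq:moments} gives the last
three claims.  Also $\sin\beta\leq|1-g(v)|\leq\mu_1|v|<\cos\pi m$,
which gives the first.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:edge}]
We have seen that $\Re\varphi>0$.  Suppose $|Z(E)|\leq1$.  We use the
inequalities
\[
\cos s\geq\frac\pi4-\frac{s^2}\pi,\qquad \sin s\geq s-\frac{s^3}6,\qquad
\sin s-s\cos s\geq\frac{s^3}3-\frac{s^5}{30}\qquad(s\geq0).
\]
We also use Chebyshev's inequality in the following form: if a
decreasing function of $s$ has positive integral against a positive
measure, then it still does after the measure is multiplied by
$e^{-as}$.  With Lemma \ref{lem:small}, these show that $\int
e^{-vs}n(ds)$ has positive real part and negative imaginary part.  They
also show that
\[
|g|^2\Im\varphi=\frac p2\,\EE\bigl[(U^p-U'^p)e^{-a(U+U')}\sin b(U-U')\bigr]
\geq b\int e^{-as}\Bigl(1-\frac{b^2s^2}6\Bigr)n(ds)>0,
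\]
and, since $\Im g_1<0$ by \eqref{eq:gS}, that
\[
\Im\bigl(g\cdot(1+\varphi)\bigr)=a\Im g_1-\EE\bigl[e^{-aU}(\sin bU-bU\cos bU)\bigr]<0 .
\]
Hence $0<\arg(1+\varphi)<\beta$ and $0<\arg Z<\pi m$.

Differentiating \eqref{eq:v} gives $E\,dv/dE=-\alpha v/(1+\varphi)$, so
\[
E\frac{d}{dE}\log|Z|=-\alpha Q\,\Re\frac{v\tilde\varphi'(v)}{(1+\varphi)Z}.
\]
By \eqref{eq:phiprime} the argument of the last fraction is
\[
\bigl(\pi m+\beta-\arg(1+\varphi)-\arg Z\bigr)+\arg\int e^{-vs}n(ds).
\]
The first term lies in $(0,\pi/2)$ and the second in $(-\pi/2,0)$.  So
$|Z|$ has negative derivative wherever $|Z|\leq1$.  As $E\to0$ we have
$\varphi\to1$, because $\Phi_0(y)$ is a multiple of $1/y$; thus $Z\to
Q+t>1$.  As $E\to\infty$ we have $v\to0$ and $Z\to t<1$.  The
proposition follows.
\end{proof}

\subsection{}\label{ss:omega}
The expression $|Z_{1/2+i\omega}(E)|^2-\cosh^2\pi\omega$ is a real
analytic function of $E$ and of the real variable $\omega^2$.  Since
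$Q_{1/2+i\omega}=Q(1+\psi_1(\frac12+m)\omega^2+\dotsb)$, its derivative
in $\omega^2$ at $(E_*,0)$ is
\[
2\psi_1(\tfrac12+m)\bigl(1-t\Re Z(E_*)\bigr)-\pi^2 .
\]
This is negative, because $\psi_1(\frac12+m)<\pi^2/2$ and $0<t\Re
Z(E_*)<1$.  So for $E$ near $E_*$ the equation
\begin{equation}\label{eq:dispersion}
|Z_{1/2+i\omega}(E)|=\cosh\pi\omega
\end{equation}
has a unique small solution $\omega(E)^2$, which is analytic and
decreasing in $E$.  We take $\omega(E)>0$ for $E<E_*$; for $E>E_*$ it
is purely imaginary.  Comparing with \eqref{eq:c}, we find
$0<c_\alpha<\infty$ and
\begin{equation}\label{eq:omega}
\frac\pi{\omega(E)}=\frac{c_\alpha}{\sqrt{E_*-E}}+O\bigl(\sqrt{E_*-E}\bigr)\qquad(E\uparrow E_*).
\end{equation}

\section{The linearized recursion}\label{s:linear}

\subsection{}\label{ss:real}
Following \cite{aat,tbt,abl}, we linearize \eqref{eq:rde} around its
real solution.  Let $E>0$.  Since $y(E)\in\sS$, we can write
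$y(E)=a_+e^{-i\pi m/2}+a_-e^{i\pi m/2}$ with $a_\pm>0$.  Let
$(x_j,\sigma_j)$ be a Poisson process on $(0,\infty)\times\{\pm\}$ of
intensity $a_\sigma mx^{-m-1}dx$, and put
\begin{equation}\label{eq:XE}
X_E=E+\sum_j\sigma_jx_j .
\end{equation}
Then $\EE e^{ikX_E}=\exp(ikE-\gamma k^my(E))$ for $k\geq0$, and $X_E$
has a bounded density and full support.  For $0<s<1$ we have
\begin{equation}\label{eq:negmoment}
\EE(-iX_E)^{-s}=\frac1{\Gamma(s)}\int_0^\infty k^{s-1}\,\EE e^{ikX_E}\,dk .
\end{equation}
Taking $s=m$ shows that $a_\sigma=\EE[|X_E|^{-m};\ \sigma X_E<0]$.
Hence $-1/X_E$ solves \eqref{eq:rde} in law with $z=E$.  Taking
$s=\alpha$ shows that
\begin{equation}\label{eq:A}
\varphi=\gamma\mu_1(A_+e^{i\pi m}+A_-e^{-i\pi m}),\qquad
A_\pm:=\EE[|X_E|^{-\alpha};\ \pm X_E>0]>0 .
\end{equation}

The variable $X=\Re Y$ has a characteristic function of the same form,
with $y(E)$ replaced by $\EE(-i\Re R)^m$.  Let $E$ be near $E_*$ and
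$\eta\leq1$.  Then this number is $y(E)+O(\delta^m)$, by Lemma
\ref{lem:y} and the inequality preceding \eqref{eq:dbound}.  So for
small $\delta$ the variable $X$ has full support and a uniformly
bounded density.  By \eqref{eq:negmoment} it satisfies
\begin{equation}\label{eq:Aclose}
\EE[|X|^{-\alpha};\ \pm X>0]=A_\pm+O(\delta^m).
\end{equation}

\subsection{}
Define a symmetric kernel on $\RR$, homogeneous of degree $-1$, by
\[
\sK(c,c')=mA_{-\sgn(c+c')}\,|c+c'|^{\alpha-1}|cc'|^{-m}.
\]
In the coordinates $c=\sigma e^{-s}$, the corresponding operator on
$L^2(\RR)$ is unitarily equivalent to convolution with the $2\times2$
matrix $\kappa_{\sigma\sigma'}(q)=\sK(\sigma e^{-q/2},\sigma'e^{q/2})$.
Explicitly,
\[
\kappa_{\sigma\sigma}(q)=mA_{-\sigma}(2\cosh\tfrac q2)^{\alpha-1},\qquad
\kappa_{\sigma,-\sigma}(q)=mA_{\sigma\sgn q}|2\sinh\tfrac q2|^{\alpha-1}.
\]
For any function $F\geq0$, and with $X'=X_E+\sigma'x$, the substitution
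$e^q=x/|X'|$ gives
\begin{equation}\label{eq:kernel}
\int_0^\infty\EE\Bigl[|X'|^{-m}F\Bigl(\frac x{|X'|}\Bigr);\ \sigma X'<0\Bigr]\frac{m\,dx}{x^{m+1}}
=\int_\RR\kappa_{\sigma\sigma'}(q)\,e^{-q/2}F(e^q)\,dq .
\end{equation}

From here on $p$ denotes a complex variable with $|\Re p|<\frac12-m$.
Let $K(p)=\int\kappa(q)e^{-pq}dq$ and $\tau=\frac12-p$.  The entries of
$K(p)$ are beta integrals:
\begin{gather*}
K_{\sigma\sigma}=mA_{-\sigma}\mathrm B(\tau-m,1-\tau-m),\\
K_{\sigma,-\sigma}=mA_{-\sigma}\mathrm B(\tau-m,\alpha)+mA_\sigma\mathrm B(1-\tau-m,\alpha).
\end{gather*}
By the reflection formula, the last two beta functions are the first
multiplied by $\sin\pi(\tau\pm m)/\sin\pi\alpha$.  Using \eqref{eq:A}
we find
\[
\Tr K=\frac{2tQ_\tau\Re\varphi}{\sin^2\pi\tau-t^2},\qquad
\det K=-\frac{Q_\tau^2|\varphi|^2}{\sin^2\pi\tau-t^2}.
\]
So for $p$ real or purely imaginary, $K(p)$ has one positive eigenvalue
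$\lambda_E(p)$ and one negative eigenvalue $\lambda^-$, and
\begin{equation}\label{eq:det}
(\lambda_E(p)-1)(1-\lambda^-)=\frac{|Z_\tau|^2-\sin^2\pi\tau}{\sin^2\pi\tau-t^2}.
\end{equation}
In particular $\lambda_E(0)<1$ for $E>E_*$.  Near $(E_*,0)$ the
eigenvalue $\lambda_E(p)$ is simple, analytic, and even in $p$.  By
\S\ref{ss:omega} there is $c_1>0$ such that
\begin{equation}\label{eq:lambda}
\lambda_{E_*}(p)=1+c_1p^2+O(p^4),\qquad
\lambda_E(0)=1+(c_1+o(1))\,\omega(E)^2\quad(E\to E_*).
\end{equation}

Below we use Mecke's formula: the expectation of a sum over the points
of a Poisson process is computed by adding one point to the process and
integrating over its position.  The next proposition is contained in
\cite{abl}; we give a short direct proof.

\begin{prop}\label{prop:loc}
If $E>E_*$, then $\delta(E+i\eta)\to0$ as $\eta\downarrow0$.
\end{prop}

\begin{proof}
Since $-1/X_E$ solves \eqref{eq:rde}, Kolmogorov's theorem lets us
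attach a real variable $R_w$ with this law to each vertex $w$ of the
tree, so that $-1/R_w=E+\sum_j\xi_{wj}R_{wj}$.  Moreover the decorated
subtrees at the children of $o$ are independent copies of the whole,
independent of the $\xi_j$.  Put $\psi(o)=R_o$ and
$\psi(wj)=-\sqrt{\xi_{wj}}R_{wj}\psi(w)$.  Then $(T-E)\psi=\mathbf 1_o$
coordinatewise.

Let $\Xi_n$ be the sum of $|\psi|$ over the $n$th generation, and let
$\mathbf e_n$ be the vector with entries $\EE[|R_o|^{m-1/2}\Xi_n;\ \sigma
R_o>0]$.  Then $\mathbf e_0$ is finite.  Mecke's formula, the
substitution $x=\xi_j|R_j|$, and \eqref{eq:kernel} give $\mathbf
e_n=K(0)\mathbf e_{n-1}$.  The Perron eigenvalue $\lambda_E(0)$ is less
than $1$, so $\psi\in\ell^1\subset\ell^2$ almost surely.  By essential
self-adjointness $\psi$ lies in the domain of $T$, and therefore $\Im
R(E+i\eta)\leq\eta\|\psi\|^2\to0$.  Since $\EE I$ is bounded, $\EE
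I^m\to0$.
\end{proof}

\begin{prop}\label{prop:deloc}
If $E<E_*$ is close enough to $E_*$, then
$\delta(E+i\eta)>e^{-3\pi/(2\omega(E))}$ for all $\eta\in(0,1]$.
\end{prop}

\begin{proof}
Suppose not, and write $\omega=\omega(E)$.  Put
$b_0=e^{0.1\pi/\omega}$, $b_1=e^{1.4\pi/\omega}$, and
$\sW=\{b_0\leq|c|\leq b_1\}$.  We estimate the norm of $\sK$ on
$L^2(\sW)$ from both sides.

Define a finite measure by $\nu(dc)=\EE[I^m;\ \Re R/I\in dc]$.  Note
that $c=\Re R/I$ equals $-X/J$, and that $I=J^{-1}(1+c^2)^{-1}$.  At
most one index $j$ has $\xi_jI_j>J/2$.  So Mecke's formula, with
$x=\xi_jI_j$, gives for $F\geq0$ supported in $\sW$
\[
\int F\,d\nu\geq\int\nu(dc')\,\EE\int_J^\infty
\frac{m\,F(c)\,dx}{x^{m+1}(x+J)^m(1+c^2)^m},\qquad
c+c'=-\frac{X-c'J}{x+J}.
\]
We keep only $|c'|\leq b_1$ and the event $|X|>5b_1J$, replace
$x^{m+1}$ by $(x+J)^{m+1}$, and change variables from $x$ to $c$.  On
this event $c$ runs over all points of $\sW$ with
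$\sgn(c+c')=-\sgn X$.  We obtain
\begin{equation}\label{eq:super}
\int F\,d\nu\geq\int_{|c'|\leq b_1}\nu(dc')\int_\sW
mA'_{-\sgn(c+c')}|c+c'|^{\alpha-1}\frac{F(c)\,dc}{(1+c^2)^m},
\end{equation}
where $A'_\pm=\EE[(|X|+b_1J)^{-\alpha};\ \pm X>5b_1J]$.

Let $\eps=(b_1\delta)^{1/8}$, which is exponentially small in
$1/\omega$.  Then $\PP(b_1J>\eps^2)\lesssim\eps^{6m}$.  Restricting to
$b_1J\leq\eps^2$ and $|X|>\eps$, and using \eqref{eq:Aclose}, we get
$A'_\pm\geq A_\pm-O(\eps^{1-\alpha}+\eps^{4m})$.  So
\eqref{eq:super} says that $\nu\geq|c|^{-m}\phi(c)\,dc$ on $\sW$, where
\[
\phi(c)=(1-\eps')\,|c|^{-m}\int_{|c'|\leq b_1}mA_{-\sgn(c+c')}|c+c'|^{\alpha-1}\nu(dc')
\]
and $\eps'$ is exponentially small in $1/\omega$.  The function $\phi$
is finite almost everywhere.  It is positive, because $X$ has full
support and $J\geq\eta$.  It satisfies
$\phi(c)\geq(1-\eps')\int_\sW\sK(c,c')\phi(c')dc'$.  By Schur's test,
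the norm of $\sK$ on $L^2(\sW)$ is at most $1+o(\omega^2)$.

On the other hand, this is the norm of convolution with $\kappa$ on an
interval of length $l=1.3\pi/\omega$.  The symbol $K(i\theta)$ is
bounded and Hermitian.  Let $e_0+\theta e_1+O(\theta^2)$ be its top
unit eigenvector near $\theta=0$.  Choose a real $F\in
C_c^\infty(0,1)$ with $\|F\|_2=1$ and $\|F'\|_2\leq1.2\pi$, and put
$F_l=F(\cdot/l)$.  The function $e_0F_l-ie_1F_l'$ is supported in
$(0,l)$, and its Fourier transform is $(e_0+\theta e_1)\hat
F_l(\theta)$.  By \eqref{eq:lambda} its Rayleigh quotient is
\[
\lambda_E(0)-(c_1+o(1))\|F'\|_2^2\,l^{-2}
\geq1+(c_1+o(1))\bigl(1-(12/13)^2\bigr)\omega^2 .
\]
This is a contradiction when $\omega$ is small.
\end{proof}

\section{Asymptotics}\label{s:asymp}

\begin{defn}
A sequence of points $z=E+i\eta$ in the upper half plane is
\emph{critical} if $E\to E_*$, $\delta(z)\to0$, and
$\eta\leq\delta(z)^2$.  We omit the index of the sequence from the
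notation, and put $L=\log(1/\delta)$.
\end{defn}

We first show that along critical sequences the nonlinear term $N$
converges on the scale $u\asymp1/\delta$.  Then we use the exact
equation to find $L$.

\begin{lem}\label{lem:moments}
For each $\tau\in[m,\frac12)$, the quantity $M(\tau)$ is bounded along
any critical sequence.
\end{lem}

\begin{proof}
Suppose this holds for $\tau_0$, as it does for $\tau_0=m$.  Let
$\tau_0<\tau<\min(2\tau_0,\frac12)$, and assume
$|Z_\tau(E_*)|\neq\sin\pi\tau$; by analyticity this excludes only a
discrete set of $\tau$.  We have $P_\tau\asymp(1+u)^{-\tau}$ and
$|P_\tau'|\lesssim(1+u)^{-1-\tau}$.  So \eqref{eq:DN},
\eqref{eq:dbound}, and \eqref{eq:Nbound} give
\[
|D|\lesssim\int_0^\infty u^{-1-\tau}\min\bigl((u\delta)^m,(u\delta)^{2\tau_0}\bigr)du+\eta^\tau
\lesssim\delta^\tau .
\]
Now $D=2m\,\EE\int P_\tau(u)I(r+2uI)^{m-1}du$, and the argument of the
integrand is at most $(1-m)\pi/2$ in absolute value.  Taking real parts
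and keeping only $1/\rho\leq u\leq2/\rho$, we get
$|D|\gtrsim\EE|R|^m\rho^\tau=\delta^\tau M(\tau)$.  So $M(\tau)$ is
bounded.  In finitely many steps we pass any given exponent below
$\frac12$, and H\"older's inequality fills in the smaller ones.
\end{proof}

\subsection{}\label{ss:limit}
Along a critical sequence $X$ converges in law to $X_{E_*}$, and
$J/\delta$ to $\gamma^{1/m}S$.  Pass to a subsequence along which
$(X,J/\delta)$ converges in law to a pair $(X_*,J_*)$.  Then
$(R,I/\delta,\rho/\delta)$ converges to
\[
R_*=-1/X_*,\qquad I_*=J_*/X_*^2,\qquad\rho_*=J_*/|X_*| .
\]
Since $X$ has a bounded density, $|R|^m$ is uniformly integrable.  By
Lemma \ref{lem:moments}, so is $(I/\delta)^m=|R|^m(\rho/\delta)^m$.
Hence $\EE I_*^m=1$.  Passing to the limit in \eqref{eq:campbell} shows
that
\begin{equation}\label{eq:linrde}
(X_*,J_*)\quad\text{has the law of}\quad
\Bigl(E_*+\sum\xi_jR_{*j},\ \sum\xi_jI_{*j}\Bigr),
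\end{equation}
where the $(R_{*j},I_{*j})$ are independent copies of $(R_*,I_*)$.

From here on $v$ is a positive real variable.  By uniform
integrability, $d(v/\delta)$ and $N_1(v/\delta)$ converge to
\[
d_*(v)=\EE\bigl[(-iR_*+2vI_*)^m-(-iR_*)^m\bigr],\qquad
N_*=\Phi_{E_*}(y+d_*)-y+\varphi d_* ,
\]
where $y$ and $\varphi$ are evaluated at $E_*$.  By Lemma
\ref{lem:moments}, \eqref{eq:dbound}, and \eqref{eq:Nbound},
\begin{equation}\label{eq:dominate}
|N_1(v/\delta)|\lesssim\min(v^m,v^{3/4}).
\end{equation}
So with $\chi_*=\arg Z(E_*)$ we may define
\[
\Theta_j=\int_0^\infty v^{-3/2}(\log v)^j\,\Re\bigl(e^{-i\chi_*/2}N_*(v)\bigr)dv\qquad(j=0,1).
\]

\begin{prop}\label{prop:wave}
We have $\Theta_0\neq0$.  The law of $(X_*,J_*)$ depends only on
$\alpha$, and hence so do $\Theta_0$ and $\Theta_1$.
\end{prop}

\begin{proof}
The argument for uniqueness is modeled on those for the smoothing
transform \cite{dl} and for traveling waves \cite{dk}.

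\medskip\noindent\textbf{An upper bound for moments.}
Fix $\tau\in(m,\frac12)$.  At infinity $P_\tau'$ is asymptotic to a
nonzero multiple of $u^{-1-\tau}$.  Divide \eqref{eq:DN} by
$\delta^\tau$ and use dominated convergence, with Lemma
\ref{lem:moments} at an exponent above $\tau$.  We find that
\eqref{eq:split} holds at $E_*$ with $D$ and $\sM_\tau[N]$ replaced by
\[
\int_0^\infty v^{-1-\tau}d_*\,dv
=\frac{\Gamma(-\tau)\Gamma(\tau-m)}{\Gamma(-m)}\,\EE\bigl[(-iR_*)^{m-\tau}(2I_*)^\tau\bigr]
\quad\text{and}\quad\int_0^\infty v^{-1-\tau}N_*\,dv .
\]
As $\tau\uparrow\frac12$, the modulus of the first is comparable to
$\EE|R_*|^m\rho_*^\tau$.  The second is analytic at $\tau=\frac12$ by
\eqref{eq:dominate}.  With $\tau=\frac12-p$ we have
$|Z_\tau|-\sin\pi\tau\asymp p^2$.  Therefore
\begin{equation}\label{eq:upper}
\EE|R_*|^m\rho_*^{1/2-p}\lesssim|\Theta_0|\,p^{-2}+p^{-1}\qquad(p\downarrow0).
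\end{equation}

\medskip\noindent\textbf{A lower bound for moments.}
Put $\Psi_\sigma(v)=\EE[|R_*|^m(1-e^{-v\rho_*});\ \sigma R_*>0]$.  In
\eqref{eq:linrde} the points $(x_j,\sigma_j)=(\xi_j|R_{*j}|,\sgn
R_{*j})$ form the Poisson process of \eqref{eq:XE}.  Given these
points, the $\rho_{*j}$ are independent, with Laplace transforms
$1-\Psi_{\sigma_j}/a_{\sigma_j}$, and $J_*=\sum x_j\rho_{*j}$.  Thus
$\Psi$ determines the law of $(X_*,J_*)$, and
\begin{equation}\label{eq:Psi}
\Psi_\sigma(v)=\EE\Bigl[|X_*|^{-m}\Bigl(1-\prod_j\Bigl(1-
\frac{\Psi_{\sigma_j}(vx_j/|X_*|)}{a_{\sigma_j}}\Bigr)\Bigr);\ \sigma X_*<0\Bigr].
\end{equation}
The law of the points $(x_j,\sigma_j)$ does not depend on the
subsequence.  Let $W(s)$ be the vector with entries
$e^{s/2}\Psi_\sigma(e^{-s})$, and write $\hat
W(p)=\int e^{-ps}W(s)ds$.  With $\tau=\frac12-p$, the entries of $\hat
W(p)$ are
\[
\tau^{-1}\Gamma(1-\tau)\,\EE[|R_*|^m\rho_*^\tau;\ \sigma R_*>0].
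\]

Replacing $1-\prod(1-\cdot)$ by the corresponding sum strictly
increases the right side of \eqref{eq:Psi}.  By Mecke's formula and
\eqref{eq:kernel}, this says that $\Delta:=\kappa*W-W$ is positive.
Let $\mathbf w_p$ be the positive unit left Perron vector of $K(p)$.
For small $p>0$ we have
\begin{equation}\label{eq:perron}
(\lambda_{E_*}(p)-1)\;\mathbf w_p\cdot\hat W(p)=\mathbf w_p\cdot\hat\Delta(p).
\end{equation}
The right side is bounded below as $p\downarrow0$, so $|\hat
W(p)|\gtrsim p^{-2}$.  By \eqref{eq:upper} we get $\Theta_0\neq0$.  By
\eqref{eq:upper} again the left side is bounded, so $\Delta$ is
integrable, and $0<\mathbf w_0\cdot\hat\Delta(0)<\infty$.

\medskip\noindent\textbf{Uniqueness.}
Let $\Psi^\sharp,W^\sharp,\Delta^\sharp$ come from another limit.
Replacing $\Psi^\sharp(v)$ by $\Psi^\sharp(\vartheta v)$ preserves
\eqref{eq:Psi} and multiplies $\hat\Delta^\sharp(0)$ by
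$\sqrt\vartheta$.  Choose $\vartheta>0$ so that $\mathbf
w_0\cdot\hat\Delta^\sharp(0)=\mathbf w_0\cdot\hat\Delta(0)$.  We claim
that then $W=W^\sharp$.  We have
\[
(K(p)-1)(\hat W-\hat W^\sharp)=\hat\Delta-\hat\Delta^\sharp ,
\]
and the right side is continuous up to $\Re p=0$.  By \eqref{eq:lambda}
and the choice of $\vartheta$, it follows that $\hat W-\hat
W^\sharp=o(|p|^{-2})$ as $p\to0$ with $\Re p>0$.  For real
$\theta\neq0$ the entries of $K(i\theta)$ are smaller in modulus than
those of $K(0)$, and they tend to $0$ at infinity.  Since
$\|K(0)\|=1$, the inverse of $K(p)-1$ is bounded when $|\Im p|$ is
bounded below and $\Re p$ is small.

Now let $p\downarrow0$ through real values.  As $e^{-s/2}W$ is
decreasing, $\sup e^{-ps}|W|\lesssim|\hat W(p)|\lesssim p^{-2}$.  The
same bound then holds for $\Delta\leq\kappa*W$, so
$\|e^{-ps}\Delta\|_2^2\lesssim p^{-2}$, and likewise for
$\Delta^\sharp$.  Let $\Omega$ be the vector with entries
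$|W_\sigma-W_\sigma^\sharp|$.  Plancherel's theorem gives
$\|e^{-ps}\Omega\|_2^2=o(p^{-3})$.  Since $|\Omega|\lesssim e^{s/2}$,
the Cauchy--Schwarz inequality on $s>0$ gives
$\hat\Omega(2p)=o(p^{-2})$.

But \eqref{eq:Psi} implies $\kappa*\Omega-\Omega\geq0$, and
\eqref{eq:perron} holds with $W,\Delta$ replaced by
$\Omega,\kappa*\Omega-\Omega$.  Its left side now tends to $0$.  By
Fatou's lemma $\kappa*\Omega-\Omega=0$, and then the same identity at a
small $p>0$ gives $\Omega=0$.  This proves the claim.  Finally the
normalization $\EE|R_*|^m\rho_*^m=1$ forces $\vartheta=1$.
\end{proof}

Thus the convergence in \S\ref{ss:limit} holds along every critical
sequence.  We can now prove the quantization condition.  When
$\omega=0$ we read $\sin(\omega s)/\omega$ as $s$.

\begin{prop}\label{prop:quant}
Let $\omega=\omega(E)$ and $L'=L+\log16-2$.  Along any critical
sequence for which $|\omega|L$ is bounded, we have
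\begin{equation}\label{eq:quant}
\frac{\sin\omega L'}{\omega}=-\frac{\Theta_1}{\Theta_0}\cos\omega L'+o(1).
\end{equation}
\end{prop}

\begin{proof}
Take $\tau=\frac12+i\omega$.  By \eqref{eq:dispersion} the left side of
the first equation in \eqref{eq:split} vanishes, so
\begin{equation}\label{eq:zero}
\int_0^\infty P_\tau'(u)\,\Re\bigl(e^{-i\chi/2}N(u)\bigr)du=0 .
\end{equation}
The expansion of $P_\tau$ at infinity \cite[9.132.2]{gr} is
\[
P_\tau(u)=\sum_\pm\frac{\Gamma(\pm2i\omega)}{\Gamma(\frac12\pm i\omega)^2}\,
u^{-1/2\pm i\omega}\,{}_2F_1\bigl(\tfrac12\mp i\omega,\tfrac12\mp i\omega;1\mp2i\omega;-1/u\bigr).
\]
Hence for $u\geq2$ we have
\[
-2\pi u^{3/2}P_\tau'(u)=\frac{H(\omega,1/u)u^{i\omega}-H(-\omega,1/u)u^{-i\omega}}{2i\omega},
\]
where $H$ is analytic and
\[
H(\omega,0)=\frac{\pi(1-2i\omega)\Gamma(1+2i\omega)}{\Gamma(\frac12+i\omega)^2}
=e^{i\omega(\log16-2)}+O(\omega^2).
\]
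So for small complex $\omega$, and $u=v/\delta\geq2$,
\begin{equation}\label{eq:Pasymp}
-2\pi u^{3/2}P_\tau'(u)=\frac{\sin\omega(L'+\log v)}{\omega}
+O\Bigl(u^{|\omega|}\Bigl(|\omega|+\frac{\log u}u\Bigr)\Bigr).
\end{equation}

Divide \eqref{eq:zero} by $\sqrt\delta$.  Fix $\tau_1$ with
$\max(m,\frac14)<\tau_1<\frac12$.  Then eventually
$|P_\tau'|\lesssim(1+u)^{-1-\tau_1}$, so by \eqref{eq:Nbound} the term
$N_2$ contributes $O(\eta^{\tau_1}/\sqrt\delta)=o(1)$.  By
\eqref{eq:dominate} the range $u\leq2$ contributes $O(\delta^{1/4})$ to
the term $N_1$.  Since $|\omega|L$ is bounded we have
$u^{|\omega|}\lesssim v^{|\omega|}$, so by \eqref{eq:dominate} and
dominated convergence the error in \eqref{eq:Pasymp} contributes
$o(1)$.  In the main term we expand the sine of the sum and use
dominated convergence once more.  The result is
\[
(\Theta_0+o(1))\frac{\sin\omega L'}\omega+(\Theta_1+o(1))\cos\omega L'=o(1).
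\]
Since $\Theta_0\neq0$ and $\cos\omega L'$ is bounded, \eqref{eq:quant}
follows.
\end{proof}

\subsection{}
We now prove Theorem \ref{thm:main}.

\begin{proof}
Take any sequence $z=E+i\eta$ as in the theorem.  We first claim that
$\delta\to0$.  Otherwise $\delta\geq\delta_0>0$ along a subsequence.
For each large integer $j$, choose $E_j>E_*$ with
$|\omega(E_j)|\leq1/j$.  By Proposition \ref{prop:loc} we can choose a
point $E+i\eta$ of the subsequence with
\[
\omega(E)\leq1/j,\qquad\eta\leq e^{-2j},\qquad\delta(E_j+i\eta)<e^{-j}.
\]
By continuity, $\delta=e^{-j}$ at some point of the segment from
$E+i\eta$ to $E_j+i\eta$.  These points form a critical sequence with
$|\omega|L\leq1$.  Along it $\sin(\omega L')/\omega\gtrsim L\to\infty$,
whether $\omega$ is real or imaginary.  This contradicts
\eqref{eq:quant} and proves the claim.

By Proposition \ref{prop:deloc} we have $\omega L<3\pi/2$.  With
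\eqref{eq:omega}, this shows that eventually $\eta\leq\delta^2$.  So
our sequence is critical and \eqref{eq:quant} applies.  Its left side
is bounded while $L'\to\infty$ and $\omega\to0$.  This forces $\omega
L'\to\pi$, and then $\pi/\omega-L'\to\Theta_1/\Theta_0$.  By
\eqref{eq:omega},
\begin{equation}\label{eq:final}
\delta(z)\sim16\,e^{\Theta_1/\Theta_0-2}\,/\,V(E).
\end{equation}

Since $I/\delta\to I_*$ in law, this proves (i).  Next,
$\log(I/\delta)=\log(J/\delta)-2\log|Y|$ is bounded in $L^2$.  Indeed,
$J/\delta$ has the law of $\eta/\delta+\gamma^{1/m}S$, while $|Y|$ is
controlled from above by Lemma \ref{lem:y} and from below by the
bounded density of $X$.  So $\EE\log(I/\delta)\to\EE\log I_*$, which
proves (ii).

For (iii) we write $2I^2=|r|^2+\Re r^2$.  By \eqref{eq:laplace}, $\EE
r^2=\int_0^\infty k\,\EE e^{-kh}dk$ is bounded.  In
$|r|^2=\int_0^\infty\int_0^\infty e^{-ah-b\bar h}\,da\,db$ we use the
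symmetry in $a,b$ and substitute $a=k(1+u)$, $b=ku$, $u=v/\delta$.
This gives
\[
\delta\,\EE|r|^2=2\Re\int_0^\infty\!\!\int_0^\infty
k\exp\bigl(ikz-2kv\eta/\delta-\gamma k^my_z(v/\delta)\bigr)\,dk\,dv .
\]
Since $\Re y_z(v/\delta)\gtrsim(1+v)^m$, dominated convergence shows
that this has a finite limit depending only on $\alpha$.  To see that
the limit is positive, let $s>0$.  By \eqref{eq:laplace} and
\eqref{eq:dbound},
\[
\EE\bigl[re^{-s(J-\eta)}\bigr]=\int_0^\infty e^{ikz-\gamma k^my_z(s/2k)}dk
=\EE r+O\bigl((s\delta)^m\bigr).
\]
Take $s=\eps/\delta$ with $\eps$ small and fixed.  By Lemma
\ref{lem:y}(iii) the real part is bounded below.  But
$Ie^{-s(J-\eta)}=|r|^2Je^{-s(J-\eta)}\leq(\eta+1/s)|r|^2$.  So
$\delta\,\EE|r|^2\gtrsim1$, and (iii) follows from \eqref{eq:final}.
\end{proof}

\begin{remark}
The prefactor in \eqref{eq:final} is expressed through the solution of
\eqref{eq:linrde}, and we do not have a closed form for it.  Also,
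Theorem \ref{thm:main} concerns the limit in which $N\to\infty$ first.
It gives the asymptotics of the scale defined in \cite{tbt} from the
typical local density of states.  That this scale governs the level
statistics at finite $N$ is supported there by numerics, and is not
proved here.
\end{remark}

\end{document}
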